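# The formal group of an H-space in Morava theory is a product of Ravenel–Wilson groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buchstaber and Lazarev determined the height, dimension, Serre dual and isogeny class of the formal groups $K(n)^*K(\mathbb Z,q+1)$. We extend their theorem to every H-space whose Morava K-theory is a power series ring on finitely many even generators. The group law is automatically associative, commutative and of finite height. Over the Lubin–Tate ring of $\bar{\mathbb F}_p$, it is isomorphic to a product of the formal groups of Eilenberg–Mac Lane spaces. This holds at all primes and heights, and follows from a classification of $p$-divisible groups with power operations.

## 1. Introduction

Fix a prime $p$, possibly $2$, and $n\ge1$. Put $k=\bar{\mathbb F}_p$, $W=W(k)$ and $Q=W[1/p]$. Let $\Gamma$ be the Honda formal group, with $[p](T)=T^{p^n}$. Let $G$ be its universal deformation over
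$$A=W[[u_1,\dots,u_{n-1}]],$$
chosen with coefficients in $\mathbb Z_p[[u_1,\dots,u_{n-1}]]$. Write $\mathfrak m$ for the maximal ideal of $A$ and $L$ for its fraction field. Let $E$ be the associated Morava E-theory, and let $K=E/\mathfrak m$ be 2-periodic Morava K-theory over $k$.

An *H-space* is a pointed space with a multiplication that is unital up to homotopy. Neither associativity nor commutativity is assumed. Call $X$ *smooth* if $K^1X=0$ and $K^0X\cong k[[T_1,\dots,T_d]]$ as a topological algebra, for some finite $d$. Put
$$\mathbb G_X=\operatorname{Spf}E^0X,\qquad G_q=\mathbb G_{K(\mathbb Z,q+1)}\quad(1\le q\le n),\qquad G_0=\mathbb Q_p/\mathbb Z_p .$$

### Previous results

Ravenel and Wilson [RW] computed the Morava K-theory of Eilenberg–Mac Lane spaces. For odd $p$, Buchstaber and Lazarev [BL] showed that the special fibre of $G_q$ is $p$-divisible of height $\binom nq$ and dimension $\binom{n-1}{q-1}$. They also showed that it is isoclinic and Serre dual to the special fibre of $G_{n-q}$.

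Peterson [Pe], and Hopkins and Lurie [HL, §§2–3] at all primes, lifted the computation to E-theory: $G_q$ is the $q$-th exterior power of $G$. Such exterior powers were constructed algebraically by Hedayatzadeh [He]. We use these results in the following form.

> **(EM)** For $1\le q\le n$, the space $K(\mathbb Z,q+1)$ is smooth. The group $G_q$ is $p$-divisible of height $\binom nq$ and dimension $\binom{n-1}{q-1}$, and $T_pG_q\cong\Lambda^qT_pG$ as $\operatorname{Gal}(\bar L/L)$-modules.

Hopkins, Ravenel and Wilson [HRW] showed that Morava K-theory does not see the $k$-invariants of homotopy commutative H-spaces that are finite Postnikov systems. They also treated certain spaces in $\Omega$-spectra.

All these results start from information about the homotopy type. They do not determine which finite-dimensional formal groups arise from H-spaces in general, the question that motivates [BL].

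### New results

**Theorem A.** *Let $X$ be a smooth H-space.*

1. *$\mathbb G_X$ is an associative, commutative, $p$-divisible formal group.*
2. *There are unique integers $m_q\ge0$ such that, over $A$,*
$$\mathbb G_X\cong G_1^{m_1}\times\dots\times G_n^{m_n}.$$
*Every tuple $(m_q)$ occurs. The height is $\sum m_q\binom nq$, the dimension is $\sum m_q\binom{n-1}{q-1}$, and the Serre dual is $\prod G_{n-q}^{m_q}$.*
3. *Every pointed map $X\to X'$ of smooth H-spaces induces a homomorphism $\mathbb G_X\to\mathbb G_{X'}$, whether or not it is an H-map. In particular, the group law does not depend on the multiplication of $X$. Moreover,*
$$\operatorname{Hom}(\mathbb G_X,\mathbb G_{X'})\cong\prod_q \operatorname{Mat}_{m'_q\times m_q}(\mathbb Z_p).$$

**Corollary.** *A finite-dimensional formal Lie group over $k$ is the formal group $\operatorname{Spf}K^0X$ of a smooth H-space if and only if it is a product of special fibres of $G_1,\dots,G_n$. If two smooth H-spaces have isogenous formal groups over $k$, then their formal groups over $A$ are isomorphic.*

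For example, only the slopes $1/n,\dots,n/n$ occur, and a one-dimensional group has height $1$ or $n$. For $n=2$, the only supersingular groups that occur are the powers of $\Gamma$.

Theorem A rests on an algebraic classification. "Power operations" is defined in §2.

**Theorem B.** *A $p$-divisible group over $A$ has power operations if and only if it is isomorphic to $\prod_{q=0}^nG_q^{m_q}$ for some $m_q\geq 0$. In particular, every formal group or $p$-divisible group over the $\mathbb E_\infty$-ring $E$, in the sense of [Lu], has an underlying group of this form.*

These theorems classify the groups. We do not claim that the isomorphism in Theorem A is induced by a map of spaces.

**Method.** Power operations force the period map of the group to factor through the Gross–Hopkins map to $\mathbb P^{n-1}$. The resulting map on $\mathbb P^{n-1}$ is algebraic, and a differential Galois argument shows that it is $SL_n$-equivariant. Slopes at the generic point of $A/p$ then leave only exterior powers. The Galois argument is modelled on proofs of Ax–Schanuel type theorems. The last step parallels the appearance of minuscule weights in work of Satake, Deligne and Serre.

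## 2. Power operations

A *formal H-space* over $A$ is $\operatorname{Spf}A[[T_1,\dots,T_d]]$ with a multiplication $\mu$ such that $\mu(T,0)=T=\mu(0,T)$. A *pointed map* is a tuple of power series without constant term. It is a *homomorphism* if it preserves $\mu$.

Let $\sigma$ act on $A$ by Frobenius on $W$, fixing the $u_i$. Write $H^{(r)}=(\sigma^r)^*H$, so that $G^{(r)}=G$. A *point* is a local $W$-algebra map $x:A\to S$, where $S$ is complete noetherian local with residue field $k$. We write $H_x$ for the base change and $H_k$ for the special fibre.

**Definition.** A formal H-space or $p$-divisible group $H$ over $A$ *has power operations* if the following holds for all points $x,y:A\to S$ and all $r\ge1$. Whenever $\mathrm{Frob}^r:\Gamma\to\Gamma$ lifts to a homomorphism $G_x\to G_y$, the map $\mathrm{Frob}^r:H_k\to H_k^{(r)}$ lifts to a homomorphism $H_x\to H^{(r)}_y$.

Applying this to $[p]:G\to G$ gives a lift of $\mathrm{Frob}^n$,
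$$\psi:H\to H^{(n)}.$$
This is the Adams operation used by Ando and by Rezk; see [R2].

**Lemma 2.1.** *If $X$ is a smooth H-space, then $\mathbb G_X$ is a formal H-space with power operations, natural for pointed maps. The underlying group of a formal group or $p$-divisible group over $E$ also has power operations.*

*Proof.* Since $K_*X$ is even, $L_{K(n)}(E\wedge X_+)$ is the completion of a sum of copies of $E$ [HS, §8]. So $B=E^0X$ is a product of copies of $A$. It is flat and $\mathfrak m$-adically complete, and $B/\mathfrak mB=K^0X$.

Lift the $T_i$ to reduced classes in $B$. Each $B/\mathfrak m^jB$ is an iterated extension of finitely many copies of $k[[T]]$, so it is noetherian and $(T)$-adically complete. We obtain a map $A[[T]]\to B$ of flat complete modules. It is an isomorphism modulo $\mathfrak m$, hence an isomorphism. By the Künneth theorem for $K$, the same argument gives $E^0(X\times X)=A[[T,T']]$.

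We now use the theory of Ando, Hopkins and Strickland, as stated in [R1, §§11–12] and [R2, §3]. Lifts of $\mathrm{Frob}^r$ between deformations of $\Gamma$ are classified by a complete local ring $A_r$. It has source and target maps $s,t:A\to A_r$, and is finite free via $s$. For every $K(n)$-local $\mathbb E_\infty$-$E$-algebra $R$ there is a natural ring map
$$P_r:\pi_0R\to A_r\otimes_{s,A}\pi_0R.$$
It extends $t$, and modulo the maximal ideal of $A_r$ it is the $p^r$-th power map.

Take $R=E^{X_+}$ and put $\Psi_i=P_r(T_i)\in A_r[[T]]$. Naturality for the base point gives $\Psi(0)=0$. Thus $P_r$ is $(T)$-adically continuous, and $\Psi$ is a pointed map $s^*\mathbb G_X\to t^*\mathbb G_X$ lifting $\mathrm{Frob}^r$. Naturality for the projections and the multiplication of $X\times X$ shows that $\Psi$ is a homomorphism.

A lift $G_x\to G_y$ is classified by a map $z:A_r\to S$ with $zs=x$ and $zt=y\sigma^r$. Base change of $\Psi$ along $z$ gives the required lift.

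For a formal group over $E$, apply the same argument to its ring of functions. For a $p$-divisible group over $E$, apply $P_r$ to the finite flat $E$-algebras of functions on its $p^\nu$-torsion. All these algebras are $K(n)$-local, since their homotopy groups are $\mathfrak m$-adically complete. ∎

## 3. Commutativity and finite height

**Lemma 3.1.** *Let $H,H'$ be formal H-spaces over $A$ with homomorphisms $\psi,\psi'$ lifting $\mathrm{Frob}^n$. Every pointed map $g:H\to H'$ with $\psi'g=g^{(n)}\psi$ is a homomorphism.*

*Proof.* Let $\psi_r:H\to H^{(nr)}$ be the $r$-fold twisted iterate of $\psi$, and define $\psi'_r$ likewise. An element of $A$ that vanishes at all $W$-valued points is zero, so we may base change along such a point.

Put $Z_r=\operatorname{Spec}W[[T]]/(\psi_r(T))$. This scheme is closed under $\mu$. It is finite and flat over $W$, because $\psi_r(T)\equiv T^{p^{nr}}\pmod p$.

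*The Jacobian $d\psi_r(0)$ is invertible over $Q$.* We use the classical argument of Hopf and Cartier. Suppose that $v$ is in its kernel and $v_j\ne0$. Over $Q[\epsilon_1,\dots,\epsilon_m]/(\epsilon_i^2)$, multiply the points $\epsilon_1v,\dots,\epsilon_mv$ of $Z_r$ with any bracketing. The product is $(\sum\epsilon_i)v$ plus terms of higher order. At this point $T_j^m$ takes the value $m!\,v_j^m\epsilon_1\cdots\epsilon_m\neq0$. Since $m$ is arbitrary, $T_j$ is not nilpotent in the local ring of $Z_{r,Q}$ at $0$. This contradicts finiteness.

Now let $t$ be a point of $Z_r$ over a finite extension of $W$. The Jacobian of $Y\mapsto\mu(t,Y)$ at $0$ is congruent to the identity, and $\psi_r(\mu(t,Y))=\psi_r(Y)$. So $d\psi_r(t)$ is invertible over $\bar Q$, and $Z_{r,Q}$ is reduced. The same statements hold for $H'$.

Consider the two tuples of power series
$$g(\mu(t,Y))\qquad\text{and}\qquad\mu'(g(t),g(Y)).$$
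Both have constant term $g(t)\in Z'_r$, and $\psi'_r$ sends both to $\psi'_r(g(Y))$. By the formal inverse function theorem at $g(t)$, they are equal.

Hence each $Y$-coefficient of $g(\mu(T,Y))-\mu'(g(T),g(Y))$ vanishes at all $\bar Q$-points of $Z_r$. By flatness and reducedness, it lies in $(\psi_r(T))\subset(p,T)^{r+1}$. This holds for all $r$, so the coefficient is zero. ∎

**Proposition 3.2.** *A formal H-space $H$ with power operations is a commutative $p$-divisible formal group.*

*Proof.* By Lemma 3.1, $\mu:H\times H\to H$ is a homomorphism. The Eckmann–Hilton argument shows that $\mu$ is associative and commutative. Inverses exist by the formal implicit function theorem.

Let $o:A\to W$ be the point $u_i=0$, and let $\omega$ be the module of invariant differentials of $H_o$. Let $\mathbf M$ be the contravariant Dieudonné module of $H_k$. It is the inverse limit of the finite length modules $\mathbf M/F^j\mathbf M$. Fontaine [Fo, Ch. IV, §1] constructs a natural $W$-linear map $\omega\to\mathbf M$ inducing $\omega/p\omega\cong\mathbf M/F\mathbf M$, with no assumption on the height. Let $\mathbf L$ be its image.

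The map $\psi:H_o\to H_o^{(n)}$ lifts $\mathrm{Frob}^n$, and its differential is divisible by $p$. Naturality gives $F^n\mathbf L\subset p\mathbf L$. Hence the finitely generated $W$-module
$$\mathbf M'=\mathbf L+F\mathbf L+\dots+F^{n-1}\mathbf L$$
is $F$-stable. Since $\mathbf M=\mathbf L+F\mathbf M$, it surjects onto every $\mathbf M/F^j\mathbf M$. It is linearly compact, so $\mathbf M'=\mathbf M$.

Thus $\mathbf M/p\mathbf M$, the Dieudonné module of $H_k[p]$, has finite length. So $[p]$ is finite flat on $H_k$, and therefore on $H$. ∎

## 4. Period maps

### Standard facts

Let $\varphi:A\to A$ be the Frobenius lift with $\varphi(u_i)=u_i^p$. For a $p$-divisible group $H$ over $A$, let $\mathcal D(H)$ be its contravariant Dieudonné crystal evaluated on $A$. This is a finite free module with an integrable connection, a horizontal $\varphi$-semilinear map $F$, and a Hodge summand $\mathrm{Fil}=\omega_H$.

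Let $N(H)$ be the isocrystal of $H_k$. Its slopes lie in $[0,1]$, and slope $0$ corresponds to the étale part. Put $M=N(G)$, which has dimension $n$ and slope $1/n$.

Let $\mathfrak X$ be the rigid generic fibre of $\operatorname{Spf}A$, an open polydisc, and let $\mathcal O$ be its ring of functions.

**(D1)** There is a natural $F$-equivariant identification $\mathcal D(H)\otimes_A\mathcal O=N(H)\otimes_Q\mathcal O$, under which $N(H)$ is the space of horizontal sections. So each $x\in\mathfrak X(\bar Q)$ determines a subspace $\mathrm{Fil}_x\subset N(H)\otimes\bar Q$. It is the Hodge filtration of $H_x$, and is functorial for homomorphisms $H_x\to H'_y$. See [Ka, 3.1] and [RZ, 5.15].

**(D2)** (Weak admissibility.) For a subisocrystal $N'\subset N(H)$, the dimension of $N'\cap\mathrm{Fil}_o$ is at most the sum of the slopes of $N'$, counted with multiplicity. Equality holds for $N'=N(H)$, and hence for direct summands of the filtered isocrystal. See [RZ, Ch. 1].

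**(D3)** (Gross–Hopkins.) The map $\pi:\mathfrak X\to\mathbb P(M)$ sending $x$ to the line $\mathrm{Fil}_x$ is an étale covering map, and in particular is surjective. If $\pi(x)=\pi(y)$, then some $[p^a]:\Gamma\to\Gamma$ lifts to $G_x\to G_y$. See [GH, §23] and [dJ, §7].

Let $\Sigma$ be the set of points $A\to W$ with all $u_i\in p^2\mathbb Z_p$. A function in $\mathcal O$ vanishing on $\Sigma$ is zero.

**Lemma 4.1.** *Let $H,H'$ be $p$-divisible groups over $A$. A map of isocrystals $N(H')\to N(H)$ that preserves $\mathrm{Fil}_x$ for all $x\in\Sigma$ comes from $\operatorname{Hom}(H,H')\otimes\mathbb Q$.*

*Proof.* All points of $\Sigma$ agree modulo $p^2$. After multiplying by a power of $p$, the map comes from a homomorphism $\alpha:H_k\to H'_k$ that lifts over this common $W/p^2$-point. This uses the rigidity of homomorphisms up to isogeny.

The divided powers on $p^2W$ are topologically nilpotent, also for $p=2$. By Grothendieck–Messing theory [Me], $\alpha$ lifts to $H_x\to H'_x$ for every $x\in\Sigma$.

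The locus where $\alpha$ lifts is a closed formal subscheme $\operatorname{Spf}A/I$. To see this, apply [RZ, 2.9] to the automorphism $\left(\begin{smallmatrix}1&0\\ \alpha&1\end{smallmatrix}\right)$ of $H_k\times H'_k$. The ideal $I$ vanishes on $\Sigma$, so $I=0$. ∎

### Consequences of power operations

Until the end of §5, let $H$ be a $p$-divisible formal group over $A$ with power operations. Write the slope decomposition as
$$N=N(H)=\bigoplus_{0<\lambda\le1}N_\lambda.$$

**Lemma 4.2.**

1. *The projections $e_\lambda:N\to N_\lambda$ come from $\operatorname{End}(H)\otimes\mathbb Q$. In particular, $\mathrm{Fil}_x=\bigoplus_\lambda\mathrm{Fil}_xN_\lambda$ for all $x$.*
2. *A $Q$-subspace of $N$ contained in every $\mathrm{Fil}_x$ lies in $N_1$. A $Q$-subspace whose $\bar Q$-span contains every $\mathrm{Fil}_x$ equals $N$.*
3. *There is an algebraic map $f$ from $\mathbb P(M)$ to a Grassmannian of $N$, defined over $Q$, with $\mathrm{Fil}_x=f(\pi(x))$.*

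*Proof.* (1) For $x\in\Sigma$ we have $H^{(n)}_x=(\sigma^n)^*H_x$. So the isogeny $\psi_x$ gives $F^n\mathrm{Fil}_x=\mathrm{Fil}_x$. An $F^n$-stable subspace is the sum of its intersections with the $N_\lambda$. Now apply Lemma 4.1.

(2) Let $U$ be the largest subspace of the first kind and $U'$ the smallest of the second kind. Extend $\sigma$ to an automorphism $\tilde\sigma$ of $\bar Q$.

Given $x$, divide $G_x$ by a subgroup of order $p$, after a finite extension. This gives a lift $G_x\to G_y$ of Frobenius, and so a lift $H_x\to H_y^{(1)}$ of Frobenius. Therefore
$$\mathrm{Fil}_x=(F\otimes\tilde\sigma)\,\mathrm{Fil}_{\tilde\sigma^{-1}y}.$$
It follows that $FU\subset\mathrm{Fil}_x\subset FU'\otimes\bar Q$ for all $x$. Thus $FU\subset U$ and $U'\subset FU'$, and both inclusions are equalities by dimension.

By (D2), $U$ has pure slope $1$. Also by (D2), the slopes of $U'$ sum to at least $\dim\mathrm{Fil}_o$, which is the sum of the slopes of $N$. All slopes of $N$ are positive, so $U'=N$.

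(3) Suppose $\pi(x)=\pi(y)$. For some $a\geq 1$, the map $[p^a]=\mathrm{Frob}^{na}$ lifts both to $G_x\to G_y$ and to $G_y\to G_y$. We obtain isogenies
$$H_x\longrightarrow H^{(na)}_y\longleftarrow H_y$$
with the same special fibre. So $\mathrm{Fil}_x=\mathrm{Fil}_y$.

The space $\mathfrak X\times_{\mathbb P(M)}\mathfrak X$ is smooth, hence reduced. So the two pullbacks of the analytic map $x\mapsto\mathrm{Fil}_x$ to this space agree. By étale descent the map factors through $\mathbb P(M)$, and by rigid GAGA the resulting map is algebraic. ∎

## 5. Determination of the period map

Filter $\Lambda^qM$ by $\mathrm{Fil}_x=\pi(x)\wedge\Lambda^{q-1}M$.

**Proposition 5.1.** *There is an isomorphism of isocrystals $N\cong\bigoplus_{q=1}^n(\Lambda^qM)^{m_q}$ that matches $\mathrm{Fil}_x$ for every $x$.*

*Proof.* By Lemma 4.2(1), we may treat each $N_\lambda$ separately. By (D2), $\mathrm{Fil}_xN_\lambda$ has dimension $\lambda\dim N_\lambda$. In particular $\mathrm{Fil}_xN_1$ is the whole space, and $N_1\cong(\Lambda^nM)^{m_n}$ by the Dieudonné–Manin theorem.

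If $n=1$, then $\mathfrak X$ is a point, and Lemma 4.2(2) gives $N=N_1$. So assume that $n\ge2$, and fix $\lambda<1$ with $N_\lambda\ne0$. Put
$$\mathcal M=\mathcal D(G)\otimes_AL,\qquad \mathcal N=e_\lambda(\mathcal D(H)\otimes_AL),\qquad c=\lambda\dim N_\lambda .$$
From now on $f:\mathbb P(M)\to\mathrm{Gr}_c(N_\lambda)$ denotes the $\lambda$-component of the map in Lemma 4.2(3).

**Step 0: two tools.**

*The differential Galois group.* Let $\Omega=\operatorname{Frac}\mathcal O$. For the derivations $\partial/\partial u_i$, both $L$ and $\Omega$ have field of constants $Q$. Integrable connections over $L$ that become trivial over $\Omega$ form a neutral Tannakian category over $Q$. The fibre functor takes horizontal sections over $\Omega$.

Let $\mathcal G\subset GL(M)\times GL(N_\lambda)$ be the group of $\mathcal M\oplus\mathcal N$, with Lie algebra $\mathfrak g$. Tannakian duality [DM, §2] gives the following facts.

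- A subspace $S$ of a tensor construction on $M$ and $N_\lambda$ is $\mathcal G$-stable if and only if $S\otimes\Omega$ is defined over $L$. Here the $L$-structure is the same construction on $\mathcal M$ and $\mathcal N$.
- A tensor is $\mathcal G$-fixed if and only if it belongs to this $L$-structure.
- The image $\mathcal G_1$ of $\mathcal G$ in $GL(M)$ is the group of $\mathcal M$.

Frobenius preserves both the horizontal sections and the $L$-structure. So it carries $\mathcal G$-stable subspaces to $\mathcal G$-stable subspaces. By Chevalley's theorem, $\mathcal G$ is the stabilizer of one such subspace. Hence $\mathfrak g\subset F\mathfrak gF^{-1}$, with equality by dimension. Thus $\mathfrak g$ is a subisocrystal of $\operatorname{End}M\oplus\operatorname{End}N_\lambda$.

*Generic slopes.* Let $\kappa$ be an algebraic closure of $\operatorname{Frac}(A/p)$. The Frobenius-equivariant injection $A\to W(\kappa)$, $u_i\mapsto[u_i]$, extends to $L\to W(\kappa)[1/p]$. Base change along it turns $\mathcal M$ and $\mathcal N$ into isocrystals $\mathcal M_\kappa$ and $\mathcal N_\kappa$.

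The $p$-divisible group $G_\kappa$ is ordinary, so $\mathcal M_\kappa$ has slopes $0,\dots,0,1$. The slopes of $\mathcal N_\kappa$ lie in $[0,1]$, because it is a summand of the isocrystal of $H_\kappa$.

**Step 1: $\mathcal G_1$ contains $SL(M)$.**

The group $\operatorname{Aut}\Gamma$ acts compatibly on $A$, on $\mathcal O$, and on $\mathcal D(G)$ with its connection. By the argument just given for Frobenius, it normalizes $\mathcal G_1$. Its image is Zariski dense in $GL(M)$, since $\operatorname{End}(\Gamma)\otimes_{\mathbb Z_p}Q$ is a matrix algebra of degree $n$. So $\mathcal G_1$ is normal in $GL(M)$. It therefore either contains $SL(M)$ or is central.

If it were central, it would fix $\operatorname{End}M$. Then $\operatorname{End}\mathcal M=\operatorname{End}(M)\otimes_QL$, compatibly with Frobenius. So $\operatorname{End}\mathcal M_\kappa$ would have only slope $0$, which is false.

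**Step 2: $f$ is $\mathcal G$-equivariant.**

Embed the graph of $f$ in $\mathbb P(M)\times\mathbb P(\Lambda^cN_\lambda)$. Let
$$I_{a,b}\subset\operatorname{Sym}^aM^\vee\otimes\operatorname{Sym}^b(\Lambda^cN_\lambda)^\vee$$
be the space of forms of bidegree $(a,b)$ vanishing on it.

Evaluation at generators of the lines $\mathrm{Fil}\,\mathcal M$ and $\Lambda^c\mathrm{Fil}\,\mathcal N$ is an $L$-linear functional $\varepsilon$ on $\operatorname{Sym}^a\mathcal M^\vee\otimes\operatorname{Sym}^b(\Lambda^c\mathcal N)^\vee$. Since $\pi$ is surjective, $I_{a,b}$ consists exactly of the horizontal sections over $\Omega$ that are killed by $\varepsilon$.

Every subconnection of a trivial connection is spanned by horizontal sections. So $I_{a,b}\otimes\Omega$ is the largest subconnection contained in $\ker\varepsilon$. This is the common kernel of $\varepsilon$ and all its iterated covariant derivatives, so it is defined over $L$.

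Hence every $I_{a,b}$ is $\mathcal G$-stable, and so is the graph of $f$.

**Step 3: $f$ is equivariant for a representation $\rho$ of $SL(M)$.**

Let $\mathfrak k\subset\operatorname{End}N_\lambda$ be the kernel of $\mathfrak g\to\operatorname{End}M$. By Step 2, it preserves every $\mathrm{Fil}_xN_\lambda$. It is a subisocrystal of $\operatorname{End}N_\lambda$, which has slope $0$. So it is spanned by Frobenius-fixed elements.

Extend these elements by zero to $N$. By Lemma 4.1 they come from $\operatorname{End}(H)\otimes\mathbb Q$. They therefore lie in $\operatorname{End}\mathcal N$ and are $\mathcal G$-fixed. Thus $\mathfrak k$ is central in $\mathfrak g$.

By Step 1, the preimage $\mathfrak g'\subset\mathfrak g$ of $\mathfrak{sl}(M)$ is a central extension of $\mathfrak{sl}(M)$. By Levi's theorem, $[\mathfrak g',\mathfrak g']$ maps isomorphically onto $\mathfrak{sl}(M)$. So it is the graph of a representation
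$$\rho:\mathfrak{sl}(M)\to\operatorname{End}N_\lambda .$$
This graph is stable under $\mathcal G$ and Frobenius, so $\rho$ commutes with both. It integrates to a homomorphism $SL(M)\to\mathcal G$, and $f$ is $SL(M)$-equivariant by Step 2.

**Step 4: $\rho$ is a sum of exterior powers.**

Since $\rho$ is a $\mathcal G$-fixed tensor, $\rho\otimes\Omega$ descends to a Lie algebra map $\mathfrak{sl}(\mathcal M)\to\operatorname{End}\mathcal N$ over $L$. This map commutes with Frobenius. It therefore induces a map of isocrystals
$$\rho_\kappa:\mathfrak{sl}(\mathcal M_\kappa)\to\operatorname{End}\mathcal N_\kappa.$$

Let $e$ be a nonzero linear map from the slope $0$ part of $\mathcal M_\kappa$ to its slope $1$ part. It is a rank one nilpotent in the slope $1$ part of $\mathfrak{sl}(\mathcal M_\kappa)$. So $\rho_\kappa(e)^2$ lies in the slope $2$ part of $\operatorname{End}\mathcal N_\kappa$. That part is zero, because all slopes of $\operatorname{End}\mathcal N_\kappa$ lie in $[-1,1]$.

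Rank one nilpotents form a single geometric conjugacy class, so they all act with square zero. This property is unaffected by field extension, so it also holds for $\rho$.

Consequently the $\mathfrak{sl}_2$ of the highest root acts on $N_\lambda$ with weights in $\{-1,0,1\}$. If $\sum a_i\varpi_i$ is the highest weight of a constituent of $\rho$, this says that $\sum a_i\le1$. Therefore
$$N_\lambda=V_0\oplus\bigoplus_{q=1}^{n-1}\Lambda^qM\otimes V_q,\qquad V_q=\operatorname{Hom}_{\mathfrak{sl}(M)}(\Lambda^qM,N_\lambda).$$
This is a decomposition of isocrystals, because $\rho$ commutes with Frobenius.

**Step 5: the filtration.**

Write $M=\ell\oplus M'$ with $\ell$ a line. By equivariance, $f(\ell)$ is stable under the stabilizer of $\ell$ in $\mathfrak{sl}(M)$.

The element $\operatorname{diag}(n-1,-1,\dots,-1)$ acts by $n-q$ on $\ell\wedge\Lambda^{q-1}M'$, by $-q$ on $\Lambda^qM'$, and by $0$ on $V_0$. For $1\le q\le n-1$ these eigenvalues are all distinct. The exterior powers of $M'$ are absolutely irreducible under $\mathfrak{sl}(M')$. Hence there are subspaces $V'_q,V''_q\subset V_q$ with
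$$f(\ell)=V_0'\oplus\bigoplus_{q=1}^{n-1}\Big((\ell\wedge\Lambda^{q-1}M')\otimes V'_q\ \oplus\ \Lambda^qM'\otimes V''_q\Big).$$
Stability under $\operatorname{Hom}(M',\ell)$ gives $V''_q\subset V'_q$. So
$$V_0'\oplus\bigoplus_q\Lambda^qM\otimes V''_q\ \subset\ f(\ell)\ \subset\ V_0'\oplus\bigoplus_q\Lambda^qM\otimes V'_q .$$

The outer terms are $SL(M)$-stable, so these inclusions hold for every line in $M\otimes\bar Q$. Since $\lambda<1$, Lemma 4.2(2) shows that the left term is $0$ and the right term is $N_\lambda$. Thus $V_0=0$, $V''_q=0$ and $V'_q=V_q$. By equivariance, for every $x$,
$$\mathrm{Fil}_xN_\lambda=\bigoplus_q\big(\pi(x)\wedge\Lambda^{q-1}M\big)\otimes V_q .$$

If $V_q\ne0$, apply (D2) to the summand $\Lambda^qM\otimes V_q$. This gives $\lambda=\binom{n-1}{q-1}/\binom nq=q/n$. So only one $q$ occurs, and $V_q$ has slope $\lambda-q/n=0$. A Frobenius-fixed basis of $V_q$ gives the required isomorphism. ∎

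## 6. Proofs of the theorems

It remains to pass from isogenies to isomorphisms. By Tate's theorem [Ta, Theorem 4], the functor $T_p$ from $p$-divisible groups over $A$ to $\operatorname{Gal}(\bar L/L)$-modules is fully faithful.

**Lemma 6.1.** *For $1\le q,q'\le n$, the group $\operatorname{Hom}(G_q,G_{q'})$ is $\mathbb Z_p$ if $q=q'$ and is zero otherwise. A $p$-divisible group over $A$ that is isogenous to $\prod_{q=1}^nG_q^{m_q}$ is isomorphic to it.*

*Proof.* The Galois group surjects onto $GL(T_pG)=GL_n(\mathbb Z_p)$. Indeed, Drinfeld's rings of full level structures are regular local rings, hence domains [Dr, §4].

By (EM), $T_pG_q/p\cong\Lambda^q\mathbb F_p^n$. For $1\le q\le n$ these modules have distinct restricted highest weights. So they are absolutely irreducible and pairwise nonisomorphic as $SL_n(\mathbb F_p)$-modules [St]. By the density theorem and Nakayama's lemma, the map
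$$\mathbb Z_p[\operatorname{Gal}(\bar L/L)]\longrightarrow\prod_{q=1}^n\operatorname{End}_{\mathbb Z_p}(T_pG_q)$$
is surjective. With Tate's theorem, this proves the first claim.

Any stable lattice in $\bigoplus_q(T_pG_q)^{m_q}\otimes\mathbb Q$ is a module over this product of matrix rings. By Morita equivalence it is isomorphic to $\bigoplus_q(T_pG_q)^{m_q}$. Tate's theorem gives the second claim. ∎

**Proof of Theorem B.** For $q\ge1$, the group $G_q$ has power operations by Lemma 2.1. The constant group $G_0$ has them trivially, and the property passes to products.

For the converse, first apply Proposition 5.1 to $G_q$, for $q\ge1$. Since $\operatorname{End}(G_q)=\mathbb Z_p$, Lemma 4.1 shows that $N(G_q)$ is a single summand $\Lambda^jM$. Comparing the ratios of dimension to height gives $j=q$.

Now let $H$ be a $p$-divisible formal group with power operations. By Proposition 5.1, $N(H)\cong N(\prod_{q\geq 1} G_q^{m_q})$, compatibly with all $\mathrm{Fil}_x$. Apply Lemma 4.1 to this isomorphism and to its inverse. The two groups are then isogenous over $A$, and by Lemma 6.1 they are isomorphic.

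For a general $p$-divisible group $H$ with power operations, consider the connected–étale sequence
$$0\to H^\circ\to H\to(\mathbb Q_p/\mathbb Z_p)^{m_0}\to0 .$$
The formal group $H^\circ$ inherits power operations, so it suffices to split the sequence. Its class is an element $\xi$ of
$$\operatorname{Ext}^1(\mathbb Q_p/\mathbb Z_p,H^\circ)^{m_0}=H^\circ(A)^{m_0},$$
where $H^\circ(A)$ denotes the points with coordinates in $\mathfrak m$.

The map $\psi:H\to H^{(n)}$ is the identity on the constant quotient, so $\psi(\xi)=\sigma^n(\xi)$. Suppose that the coordinates of $\xi$ lie in $\mathfrak m^j$, with $j\geq 1$. Since $\psi$ lifts $\mathrm{Frob}^n$, those of $\psi(\xi)$ lie in $\mathfrak m^{j+1}$. Hence so do those of $\xi$. By induction $\xi=0$.

The statement about groups over $E$ follows from Lemma 2.1 and Proposition 3.2. ∎

**Proof of Theorem A and the Corollary.** Part (1) follows from Lemma 2.1 and Proposition 3.2.

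Theorem B gives the decomposition in (2), with $m_0=0$ because $\mathbb G_X$ is connected. The slope $q/n$ part of $N(\mathbb G_X)$ has dimension $m_q\binom nq$. So the $m_q$ are determined by the isogeny class of the special fibre. The space $\prod_qK(\mathbb Z,q+1)^{m_q}$ realizes any given tuple. These facts also prove the Corollary.

The height and dimension follow from (EM). The group $G_n$ has height and dimension $1$, and $k$ is algebraically closed, so $G_n\cong\mu_{p^\infty}$. Hence the Tate module of the Serre dual of $G_q$ is
$$\operatorname{Hom}(\Lambda^qT_pG,\Lambda^nT_pG)\cong\Lambda^{n-q}T_pG .$$
By Tate's theorem, this dual is $G_{n-q}$. This completes (2).

Finally, a pointed map $X\to X'$ commutes with $\psi$ by Lemma 2.1, so it induces a homomorphism by Lemma 3.1. Applying this to the identity of $X$, equipped with two multiplications, shows that the two group laws agree. Lemma 6.1 computes the group of homomorphisms. ∎
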